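\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem*{theo*}{Theorem}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\def\Qp{\mathbb{Q}_p}
\def\Zp{\mathbb{Z}_p}
\def\O{\mathcal{O}}
\def\FF{\mathbb{F}}
\def\M{\mathcal{M}}
\def\A{\mathcal{A}}
\def\CC{\mathcal{C}}
\def\tm{\widetilde{\mu}}
\def\GL{\mathrm{GL}}
\def\val{\operatorname{val}}
\def\haut{\operatorname{ht}}
\def\ind{\operatorname{ind}}
\def\Ind{\operatorname{Ind}}
\def\Ext{\operatorname{Ext}}

\title{Unitary completions of principal series of small slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group, of any type, over an unramified extension of $\Qp$. We consider the locally analytic principal series of $G$ whose slopes are small and whose weight is congruent to a regular weight in the lowest alcove. We prove that their universal unitary completions are nonzero. When the slopes are positive, we describe the reductions of these completions and show that they are admissible only if $G^{\rm ad}$ is a product of copies of $\mathrm{PGL}_2(\Qp)$. This proves the conjecture of Schneider--Teitelbaum and Breuil--Schneider for irreducible principal series near the ordinary locus, for a set of algebraic weights of positive density.
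\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and notation}

\subsection{Introduction}

Let $F$ be a finite extension of $\Qp$ and $\mathbf G$ a split reductive group. A crystalline parameter with regular Hodge--Tate weights determines a locally algebraic principal series of $\mathbf G(F)$, and a $p$-adic Langlands correspondence should provide unitary completions of it. For $\GL_2(\Qp)$, and parameters which are irreducible and $\varphi$-semisimple, Berger and Breuil \cite{BB} proved that the universal unitary completion is nonzero, topologically irreducible and admissible. Colmez \cite{Co} extended this to locally analytic principal series.

For other groups, even the non-vanishing is a conjecture \cite{ST,BS}. It predicts that the necessary inequalities on the slopes found by Emerton \cite{Em} are sufficient. Cases for $\GL_2(F)$ are proved in \cite{Vi,DI,As}. For $\GL_n(F)$, patching gives the parameters which lie on automorphic components of deformation rings \cite{CEG}. The analogous statement for discrete series is due to Sorensen \cite{So}. For principal series of general split groups, the closest result is that of Grosse-Kl\"onne \cite{GK}, who constructs invariant lattices by proving that universal spherical modules are free. This requires the weight to be small with respect to $p$.

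This paper treats weights which are unbounded, and need not be algebraic. Assume that $p$ is odd, that $F$ is unramified, and that the centre $\mathbf Z$ of $\mathbf G$ is connected. Let $\omega_1,\dots,\omega_n$ be fundamental coweights, and $h$ the largest height of a root. Let $m\geq1$ be an integer. A \emph{weight} is a family $\mu=(\mu_\tau)$ of characters of the maximal torus $\mathbf T$, indexed by the embeddings $\tau$ of $F$. We call it \emph{$m$-small} if
$$\langle\mu_\tau,\beta^\vee\rangle>(m-1)h^2\quad\text{and}\quad\langle\mu_\tau+\rho,\beta^\vee\rangle\leq p$$
for all $\tau$ and all positive roots $\beta$. For a continuous character $\delta$ of $\mathbf T(F)$, let $\Pi(\delta)$ be the universal unitary completion of the locally analytic principal series $I(\delta)$ (\S\ref{defPi}). If $\Pi(\delta)\ne0$, then $\delta$ is unitary on the centre and its \emph{slopes} $s_i=\val\delta(\omega_i(p))$ are $\geq0$. After an unramified twist we may thus suppose that $\delta$ is trivial on $p^{X_*(\mathbf Z)}$. The main result is proved in \S\ref{results}:

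\begin{theo*}
Suppose that $\delta$ is congruent modulo $p^m$ on $\mathbf T(\O_F)$ to an $m$-small weight $\mu$, that $s_i\geq0$ for all $i$, and that $s_1+\dots+s_n<m/4$. Then $\Pi(\delta)$ is nonzero. If moreover all the $s_i$ are positive, then:
\begin{itemize}
\item[(i)] the reduction of $\Pi(\delta)$ has the same irreducible subquotients as the universal supersingular module of weight $\mu$;
\item[(ii)] $\Pi(\delta)$ is admissible if and only if $F=\Qp$ and the root system of $\mathbf G$ is $A_1\times\dots\times A_1$.
\end{itemize}
\end{theo*}

One deduces invariant norms on non-ordinary crystalline principal series, for a set of algebraic weights which has positive density as soon as $p\geq3h$ (Corollary \ref{crys}). Exceptional groups are included. Statement (i) is a higher rank counterpart of results of Buzzard--Gee \cite{BG} and Berger \cite{Be}; see \cite{GP} for $\GL_2(F)$. The theorem falls short of the full conjecture, since the slopes are bounded in terms of $p$, the weights lie in prescribed congruence classes, and $F$ is unramified.

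No Galois representation enters the proof. Following Kohlhaase and Schraen \cite{KS}, we present $I(\delta)$ by means of $n$ commuting Hecke operators. Modulo $p^m$, a power of their product factors through the universal spherical module of weight $\mu$, on which they form a regular sequence. The slopes control the loss in this factorization, and this bounds the torsion in the presentation. For (ii), we compare two dualities along the boundary of $G$. It follows that admissibility would force the dimension of the flag variety over $\Qp$ to be at most $n$.

\subsection{Notation}

We keep the above assumptions, with $n\geq1$. The residue field of $F$ has $q$ elements, and $\val(p)=1$. The coefficient field $L$ is a finite extension of $\Qp$ containing $F$, which we enlarge when needed. Its ring of integers is $\O$, with uniformizer $\varpi$ and residue field $\FF$.

Let $\mathbf B=\mathbf{TN}$ and $\overline{\mathbf B}=\mathbf T\overline{\mathbf N}$ be opposite Borel subgroups over $\O_F$, $W$ the Weyl group and $\alpha_1,\dots,\alpha_n$ the simple roots. The $\omega_i\in X_*(\mathbf T)$ satisfy $\langle\alpha_j,\omega_i\rangle=\delta_{ij}$. They form a basis of $X=X_*(\mathbf T)/X_*(\mathbf Z)$, and $X^+=\sum\mathbb N\omega_i$. From now on
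$$G=\mathbf G(F)/p^{X_*(\mathbf Z)},$$
a group with compact centre, and $T,N,\overline N,\overline B$ are the obvious subgroups. We put $t_\eta=\eta(p)$ for $\eta\in X$, $t_i=t_{\omega_i}$ and $t_*=t_1\cdots t_n$.

Let $K=K(0)=\mathbf G(\O_F)$, let $K(j)$ be its congruence subgroups, and write $N(j)=N\cap K(j)$, and so on. The Iwahori subgroup is $I=N(0)T(0)\overline N(1)$. We set $d=\dim_{\Qp}N$. In a compact induction, $[g,v]$ denotes the translate by $g$ of the vector $v$. We fix an $m$-small weight $\mu$, which we also view as the character $\prod_\tau\tau\circ\mu_\tau$ of $\mathbf T(F)$.

\section{Representations of small weight}

In this part we show that the Hecke operators form a regular sequence on the universal spherical module of weight $\mu$. Results of this kind, and their link with Kostant's theorem, go back to \cite{GK}. We give a proof of the version that we need.

\subsection{Hecke operators}\label{hecke}

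We begin with the algebraic representations and an estimate on their lattices.

Put $\underline G=\prod_\tau\mathbf G_\O$ and $\underline N=\prod_\tau\mathbf N_\O$. For a dominant weight $\lambda$, let $V^0(\lambda)$ be the module of regular functions $f$ on $\underline G$ such that $f(g\overline b)=\lambda(\overline b)^{-1}f(g)$, with the action by left translation. Let $\O[\underline N]_\gamma$ consist of the polynomials with $f(txt^{-1})=\gamma(t)f(x)$. Here $\gamma=(\gamma_\tau)$ is a family of sums of positive roots. Its total height is $\haut\gamma$, and pairings with coweights are summed over $\tau$.

Restriction to $\underline N$ is injective, also modulo $\varpi$. It identifies the weight space $V^0(\lambda)_\gamma$ of weight $\lambda-\gamma$ with a direct summand of $\O[\underline N]_\gamma$. Comparing ranks with the Verma module gives
\begin{equation}\label{low}
V^0(\lambda)_\gamma=\O[\underline N]_\gamma\quad\text{if }\haut\gamma\leq\min_{\tau,i}\langle\lambda_\tau,\alpha_i^\vee\rangle.
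\end{equation}

Let $V^0=V^0(\mu)$, and let $v_+\in V^0$ be the vector equal to $1$ on $\underline N$. As $\mu$ lies in the closure of the lowest alcove, $\sigma=V^0/\varpi$ is an irreducible representation of $K$. So $v_+$ generates $V^0$ under $K$. We twist $V=V^0[1/p]$ by an unramified character so that it becomes a representation of $G$, and we write $\tm$ for the character of $T$ on $v_+$. Then $\val\tm(t_i)>0$. The operator $\tm(t_\eta)t_\eta^{-1}$ multiplies $V^0_\gamma$ by $p^{\langle\gamma,\eta\rangle}$.

On $\M=\ind_K^GV^0$ we define
$$T_i[g,v]=\sum_{g'K\subset Kt_iK}[gg',\tm(t_i)g'^{-1}v].$$
Under $\M[1/p]=V\otimes L[G/K]$, this is $\tm(t_i)$ times the usual operator $[Kt_iK]$. In particular the $T_i$ commute. For $\underline a\in\O^n$ we set
$$\Theta(\underline a)=\M\Big/\sum_i(T_i-a_i)\M,\qquad\Sigma(\mu)=\Theta(0)/\varpi .$$
The representation $\Sigma(\mu)$ is the \emph{universal supersingular module} of weight $\mu$.

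\begin{lemm}\label{estimate}
Let $V^1=\bigoplus_\gamma p^{\lceil\haut\gamma/h\rceil}V^0_\gamma$.
\begin{itemize}
\item[(i)] $V^1$ is stable under $I$ and under $\tm(t_\eta)t_\eta^{-1}$ for $\eta\in X^+$. It contains $v_+$ and $\tm(t_*)t_*^{-1}V^0$.
\item[(ii)] If $t_\eta\in\{t_1,\dots,t_n,t_*\}$ and $w\in W$ does not fix $\eta$, then $\tm(t_\eta)t_\eta^{-1}w^{-1}V^1\subset p^mV^0$.
\end{itemize}
\end{lemm}

\begin{proof}
In (i), only the stability under $\overline N(1)$ needs a word. The terms of order $j$ in the action of a root element of $\overline N(1)$ are divisible by $p^j$, and they increase $\haut\gamma$ by at most $jh$.

For (ii), put $s=\lceil\haut\gamma/h\rceil$. The image of $p^sV_\gamma^0$ is divisible by $p^{s+j}$, where
$$j=\langle\mu,\eta-w\eta\rangle+\langle\gamma,w\eta\rangle\geq0 .$$
We may assume $s\leq m-1$. Now $\eta-w\eta$ is a nonzero sum of positive coroots, and $|\langle\beta,w\eta\rangle|\leq h$ for every root $\beta$. Hence $j\geq(m-1)h^2+1-sh^2\geq m-s$.
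\end{proof}

\subsection{The cohomology of $N(0)$}

Here we use the smallness of $\mu$, through the following form of Kostant's theorem \cite{PT}. If $\nu$ is dominant and $\langle\nu+\rho,\beta^\vee\rangle\leq p$ for all $\beta>0$, then the weights of $H^b(\mathrm{Lie}\,\mathbf N_\FF,L(\nu))$ are the $w(\nu+\rho)-\rho$ with $\ell(w)=b$. Here $L(\nu)$ is the simple module of highest weight $\nu$.

Let $c_i(x)=t_ixt_i^{-1}$, and let $\mathrm{pr}_i$ be the reduction of $\tm(t_i)t_i^{-1}$ on $\sigma$. We have $\mathrm{pr}_i(c_i(x)v)=x\,\mathrm{pr}_i(v)$ for $x\in N(0)$. The pairs $(c_i,\mathrm{pr}_i)$ therefore define commuting endomorphisms $\theta_i$ of $H^b(N(0),\sigma)$.

\begin{lemm}\label{kostant}
If $S\subset\{1,\dots,n\}$ and $b<|S|$, then $\prod_{i\in S}(\theta_i-1)$ is nilpotent on $H^b(N(0),\sigma)$.
\end{lemm}

\begin{proof}
We pass to the Lie algebra, as in \cite{Ro}. Conjugation by $t_*$ embeds $N(0)$ in $K(1)$, and we pull back the standard $p$-valuation. By Lazard's theory \cite{La}, $\FF[[N(0)]]$ is then filtered, with graded ring the enveloping algebra of $\mathfrak n=\mathrm{Lie}\,\underline N_\FF$, graded by height. Filtering $\sigma$ by the height of its weights makes it a filtered module, whose graded module is the $\mathfrak n$-module $\sigma$.

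The Chevalley--Eilenberg resolution of $\FF$ lifts to a filtered finite free resolution, and $c_i$ lifts to a filtered semilinear endomorphism of it. Hence $H^b(N(0),\sigma)$ has a finite filtration, stable under the $\theta_i$, whose graded module is a subquotient of $H^b(\mathfrak n,\sigma)$. On the part of weight $\mu-\gamma$ of the latter, the operator corresponding to $\theta_i$ is $1$ if $\langle\gamma,\omega_i\rangle=0$, and $0$ otherwise.

By Kostant's theorem and the K\"unneth formula, the weights which occur come from families $(w_\tau)$ with $\sum\ell(w_\tau)=b$. As $b<|S|$, there is $i\in S$ such that the $i$-th simple reflection occurs in none of the $w_\tau$. For this $i$ we have $\langle\gamma,\omega_i\rangle=0$.
\end{proof}

\subsection{A free lattice}

We now pass from $N(0)$ to $G$ by filtering $\M$.

Let $\widetilde W=X\rtimes W$. For $u\in\widetilde W$ and a root $\beta$, define the integer $m_\beta(u)$ by the condition that $u^{-1}Iu$ meets the root subgroup of $\beta$ in $p^{m_\beta(u)}\O_F$. The length of $u$ is $\ell(u)=\sum_{\beta>0}|m_\beta(u)|$, and $m_\beta(ut_\eta)=m_\beta(u)-\langle\beta,\eta\rangle$.

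Call $u$ \emph{minimal} if it is the shortest element of $uW$. This means that $m_\beta(u)\leq0$ for all simple $\beta$, or equivalently for all $\beta>0$. The following standard facts result from these formulas.
\begin{itemize}
\item[(a)] $G$ is the disjoint union of the $IuK$ with $u$ minimal, and $IuI/I\to IuK/K$ is bijective for such $u$.
\item[(b)] If $u$ is minimal and $\eta\in X^+$, then $ut_\eta$ is minimal, of length $\ell(u)+\ell(t_\eta)$.
\item[(c)] Every minimal element is uniquely of the form $u_0t_\eta$, with $\eta\in X^+$ and $m_{\alpha_i}(u_0)=0$ for all $i$.
\item[(d)] The minimal elements of $Wt_iW$ other than $t_i$ are strictly shorter than $t_i$. Indeed the $t_{w\omega_i}$ all have the same length, and only the dominant one is minimal.
\end{itemize}

\begin{prop}\label{free}
For every $\underline a\in\O^n$, the Koszul complex of $(T_i-a_i)_i$ on $\M$ is a resolution of $\Theta(\underline a)$. The $\O$-module $\Theta(\underline a)$ is free, and $[1,v_+]$ is nonzero in $\Theta(\underline a)/\varpi$.
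\end{prop}

\begin{proof}
For $u$ minimal, let $\M[u]$ be the span of the $[g,v]$ with $g\in IuI$. By (a) we have $\M=\bigoplus\M[u]$, and we filter $\M$ by $\ell(u)$. By (b) and (d), $T_i-a_i$ has degree $\ell(t_i)$, with leading term
$$\widetilde T_i:\M[u]\to\M[ut_i],\qquad[g,v]\mapsto\sum_{x\in N(0)/c_i(N(0))}[gxt_i,\tm(t_i)t_i^{-1}x^{-1}v].$$
The graded pieces of the Koszul complex are complexes of finite free $\O$-modules. It is enough to show that, modulo $\varpi$, they are exact in positive degrees. Indeed they are then resolutions of free modules, and these modules are the graded pieces of $\Theta(\underline a)$. The lowest piece has $\M[1]=V^0$ as a direct summand.

By (a), (b) and (c), the graded module is the direct sum of the translates $g\M^+$, for $g\in Iu_0I/I$ and all $u_0$, of
$$\M^+=\bigoplus_{\eta\in X^+}\M[t_\eta].$$
This decomposition is compatible with the $\widetilde T_i$. Consider the Koszul complex of $\M^+/\varpi$ in a multidegree $\eta$, and let $S$ be the support of $\eta$. It is a direct sum of translates of the complex
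$$E^j=\bigoplus_{J\subset S,\ |J|=j}\M[t_J]/\varpi,\qquad t_J=\prod_{i\in J}t_i .$$
We have to prove that $H^j(E^\bullet)=0$ for $j<|S|$.

The module $\M[t_J]$ is induced from $t_JN(0)t_J^{-1}$ to $N(0)$. Shapiro's lemma identifies $H^b(N(0),\M[t_J]/\varpi)$ with $H^b(N(0),\sigma)$, and $\widetilde T_i$ with $\theta_i$. Thus $H^b(N(0),E^\bullet)$ is the Koszul complex of $(\theta_i)_{i\in S}$ on $H^b(N(0),\sigma)$. The $\theta_i$ kill its cohomology, so Lemma \ref{kostant} shows that it is exact for $b<|S|$.

Consequently the hypercohomology $\mathbb H^j(N(0),E^\bullet)$ vanishes for $j<|S|$. If $j$ is the least degree with $H^j(E^\bullet)\neq0$, then $\mathbb H^j(N(0),E^\bullet)=H^j(E^\bullet)^{N(0)}$. This is nonzero because $N(0)$ is a pro-$p$ group. So $j\geq|S|$.
\end{proof}

\section{Principal series}

In this part we compare a lattice in $I(\delta)$ with one of the lattices $\Theta(\underline a)$. We fix a continuous character $\delta:T\to L^\times$ such that $\delta\equiv\mu\pmod{p^m}$ on $T(0)$. We put $a_i=\delta(t_i)$ and $a=a_1\cdots a_n$, and we assume that $a_i\in\O$ and $\val(a)<m/4$.

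\subsection{Definition of $\Pi(\delta)$}\label{defPi}

We first exhibit the lattice which defines the universal unitary completion.

Let $I(\delta)$ be the space of locally $\Qp$-analytic functions $f:G\to L$ such that $f(g\overline b)=\delta(\overline b)^{-1}f(g)$, with the action by left translation. Root coordinates identify $N(0)$ with $\Zp^d$. Let $A^0\subset I(\delta)$ consist of the functions supported in $I\overline B=N(0)\overline B$ whose restriction to $N(0)$ lies in $\O\langle x_1,\dots,x_d\rangle$. Since $F$ is unramified, $A^0$ is the $p$-adic completion of $\O[\underline N]$. Let $e\in A^0$ be the function equal to $1$ on $N(0)$.

\begin{lemm}\label{congr}
The module $A^0$ is stable under $I$. Restriction to $\underline N$ gives an $I$-equivariant injection $V^0/p^m\hookrightarrow A^0/p^m$.
\end{lemm}

\begin{proof}
Injectivity was noted in \S\ref{hecke}, and the assertions are clear for the action of $N(0)T(0)$. For $y\in\overline N(1)$ and $x\in N(0)$, write $y^{-1}x=x't'y'$ with $x'\in N(0)$, $t'\in T(1)$ and $y'\in\overline N(1)$. The coordinates of $x'$ and of $p^{-1}\log t'$ are restricted power series in $x$ with integral coefficients. We have $(yf)(x)=\delta(t')^{-1}f(x')$.

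On $T(1)$, the character $\delta/\mu$ is the exponential of a linear form in $p^{-1}\log t'$ with coefficients in $p^m\O$. So $\delta(t')$ lies in $\mu(t')(1+p^m\O\langle x\rangle)$, which gives the lemma.
\end{proof}

For $r\geq1$, put $K_r=K\cap t_*^rIt_*^{-r}=(t_*^rN(0)t_*^{-r})\overline B(0)$. As $G/\overline B=K/\overline B(0)$, we have
\begin{equation}\label{partition}
G=\coprod_{k\in K/K_r}kt_*^rI\overline B .
\end{equation}
It follows that $I(\delta)$ is the inductive limit of the Banach spaces $\bigoplus_kkt_*^rA^0[1/p]$. Hence
$$\Lambda=\O[G]\cdot A^0$$
is open in $I(\delta)$. Every open $G$-stable $\O$-submodule contains a nonzero multiple of the bounded set $A^0$, and therefore of $\Lambda$. The universal unitary completion of $I(\delta)$ is thus
$$\Pi(\delta)=\big(\varprojlim\Lambda/p^j\Lambda\big)[1/p].$$
By its \emph{reduction} we mean $\Lambda/\varpi$. The space $\Pi(\delta)$ is nonzero, or admissible, exactly when its reduction is.

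\subsection{Another description of $\Pi(\delta)$}

We recall, with a proof, the presentation of $I(\delta)$ given in \cite{KS}.

Let $\A=\ind_I^GA^0$, and define $\mathrm{ev}:\A\to\Lambda$ by $[g,f]\mapsto gf$. For $t=t_\eta$ with $\eta\in X^+$, put
$$U_t[g,f]=\sum_{y\in N(0)/tN(0)t^{-1}}[gyt,\ x\mapsto f(ytxt^{-1})].$$
This is also $\delta(t)\sum[gg',g'^{-1}(f\cdot1_{g'I\overline B})]$, where $g'$ runs over $ItI/I$. So $U_t$ is a well defined $G$-endomorphism of $\A$, and $\mathrm{ev}\circ U_t=\delta(t)\,\mathrm{ev}$. We have $U_tU_{t'}=U_{tt'}$. Write $U_i=U_{t_i}$, $U_*=U_1\cdots U_n$ and
$$\Xi=\A\Big/\sum_i(U_i-a_i)\A .$$

\begin{prop}\label{present}
The map $\mathrm{ev}$ identifies $\Lambda$ with $\Xi/\Xi_{\rm tors}$.
\end{prop}

\begin{proof}
We must show that $\Xi[1/p]\to I(\delta)$ is injective. In $\Xi[1/p]$, any term $[g,f]$ may be replaced by $\delta(t)^{-1}U_t[g,f]$.

For $y\in N(0)$, write $gy=kt_\eta y'$ with $k\in K$, with $\eta$ in a finite subset of $X$, and with $y'$ in a compact subset of $\overline N$. If $r$ is large, then $t_*^{-r}y't_*^r\in I$ and $t_\eta t_*^r$ is dominant. So every element of $\Xi[1/p]$ is a finite sum of terms $[kt_\eta,f]$ with $\eta\in X^+$.

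Applying a suitable $U_t$ to each of these terms, we rewrite the sum as $\sum_{k\in K/K_r}[kt_*^r,f_k]$ for a single $r$. By (\ref{partition}), the functions $kt_*^rf_k$ have disjoint supports. If their sum is zero, then all the $f_k$ are zero.
\end{proof}

\subsection{From one weight to the other}

We now link $\A$ and $\M$ modulo $p^m$. For $m=1$, the maps $\varphi$ and $\psi$ below are familiar from the mod $p$ theory of regular weights \cite{He}.

\begin{prop}\label{shift}
There are $G$-equivariant maps
$$\Phi:\A/p^m\to\M/p^m,\qquad\Psi:\M/p^m\to\A/p^m$$
which intertwine $U_i$ and $T_i$ for all $i$, and satisfy
$$\Psi\Phi=U_*^2,\qquad\Phi\Psi=(T_1\cdots T_n)^2,\qquad\Psi[1,v_+]=U_*[1,e].$$
\end{prop}

\begin{proof}
Let $\overline V{}^1$ be the image of $V^1$ in $V^0/p^m$, and put $\A^1=\ind_I^G\overline V{}^1$. By Lemmas \ref{congr} and \ref{estimate}(i), $\A^1$ is a submodule of $\A/p^m$ which is stable under the $U_t$. On it,
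\begin{equation}\label{Uformula}
U_t[g,v]=\sum_{g'I\subset ItI}[gg',\tm(t)g'^{-1}v].
\end{equation}

For $f\in A^0$, the $\gamma$-component of $x\mapsto f(yt_*xt_*^{-1})$ is divisible by $p^{\haut\gamma}$. It vanishes modulo $p^m$ if $\haut\gamma\geq m$. Otherwise it lies in $V^1$, by (\ref{low}). Hence $U_*$ maps $\A/p^m$ into $\A^1$.

Define $\varphi:\A^1\to\M/p^m$ and $\psi:\M/p^m\to\A^1$ by
$$\varphi[g,v]=[g,v],\qquad\psi[g,v]=\sum_{g'I\subset Kt_*I}[gg',\tm(t_*)g'^{-1}v].$$
The map $\psi$ is well defined by Lemma \ref{estimate}(i). The map $\varphi$ is surjective, because $v_+$ generates $V^0$ under $K$.

From $K=\bigcup_wIw\overline B(0)$ we get $Kt_iK=\bigcup_wIwt_iK$ and $Kt_*I=\bigcup_wIwt_*I$. For $v\in\overline V{}^1$, Lemma \ref{estimate}(ii) kills all the terms of $T_i[g,v]$ and $\psi[g,v]$, except those in the cell $w=1$. Comparing with (\ref{Uformula}), we find
$$T_i\varphi=\varphi U_i,\qquad\psi\varphi=U_* .$$
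As $\varphi$ is surjective, these relations imply $\psi T_i=U_i\psi$ and $\varphi\psi=T_1\cdots T_n$. It remains to take $\Phi=\varphi U_*$ and $\Psi=\psi$.
\end{proof}

\begin{theo}\label{compare}
The map $\Psi$ induces a $G$-equivariant map $\Theta(\underline a)/p^m\to\Lambda/p^m$ which sends $[1,v_+]$ to $ae$. Its kernel is contained in $\varpi\Theta(\underline a)/p^m$, and its image contains $a^2\Lambda/p^m\Lambda$.
\end{theo}

\begin{proof}
The maps $\Phi$ and $\Psi$ induce maps between the Koszul homology groups of $(U_i-a_i)_i$ on $\A/p^m$ and of $(T_i-a_i)_i$ on $\M/p^m$. Both composites are multiplication by $a^2$. By Proposition \ref{free}, $H_1(\M/p^m)=0$. So $a^2$ kills $H_1(\A/p^m)$.

Since $\A$ is torsion free, $H_1(\A/p^m)$ surjects onto $\Xi[p^m]$. Thus $a^2$ kills $\Xi[p^m]$. It then kills all of $\Xi_{\rm tors}$. Otherwise some element would have annihilator exactly $\varpi a^2\O$, and this ideal contains $p^m$.

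We compose $\Psi:\Theta(\underline a)/p^m\to\Xi/p^m$ with the surjection onto $\Lambda/p^m$ of Proposition \ref{present}. The assertion on the image follows from $\Psi\Phi=a^2$. If $x$ is in the kernel, then $\Psi x$ comes from $\Xi_{\rm tors}$. So $a^2\Psi x=0$, and applying $\Phi$ gives $a^4x=0$. As $\Theta(\underline a)$ is free and $\val(a^4)<m$, the element $x$ is divisible by $\varpi$.
\end{proof}

\section{Non-vanishing and admissibility}

Theorem \ref{compare} reduces our questions to $\Sigma(\mu)$. In this part we decide when $\Sigma(\mu)$ is admissible, and then draw the consequences. For $\GL_2(F)$, a stronger statement than Proposition \ref{nonadm} is proved in \cite{Sc} when $[F:\Qp]=2$.

We write $P_i$ for the maximal standard parabolic subgroup attached to $\alpha_i$, and $N_i$ for its unipotent radical. Ext groups are taken among smooth representations over $\O_r=\O/\varpi^r$.

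\subsection{Two lemmas}

The first lemma describes $G$ at infinity. It is an elementary form of Bernstein's theory of asymptotics (see \cite{BK}).

Let $\CC$ be the module of functions $G\to\O_r$ which are invariant on both sides under some compact open subgroup. Let $\CC_c$ be the submodule of functions with compact support. The group $G$ acts on both by right translation.

\begin{lemm}\label{boundary}
The representation $\CC/\CC_c$ has a filtration with graded pieces $\Ind_{P_i}^GE_i$, for $1\leq i\leq n$, where $E_i$ is a smooth representation of $P_i$ which is trivial on $N_i$.
\end{lemm}

\begin{proof}
Let $\Omega$ be the Stone space of the Boolean algebra of subsets of $G$ which are bi-invariant under some compact open subgroup. Then $G$ is open and dense in $\Omega$, it acts continuously on $\Omega$ from the right, and $\CC/\CC_c$ is the module of locally constant functions on $\Omega\smallsetminus G$.

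Write $g=kt_\eta k'$ with $k,k'\in K$ and $\eta\in X^+$. Let $\Omega_i$ be the intersection over $j$ of the closures of the sets $\{g:\langle\alpha_i,\eta\rangle\geq j\}$. The $\Omega_i$ are closed, and their union is $\Omega\smallsetminus G$.

Choose an irreducible $F$-representation $Y$ of $\mathbf G^{\rm ad}$ whose lowest weight is a negative multiple of the $i$-th fundamental weight. The other weight spaces span a hyperplane $H$ with stabilizer $P_i$. The map $G\to\mathbb P(\mathrm{End}\,Y)$ extends continuously and equivariantly to $\Omega$, because its reduction modulo $p^j$ is bi-invariant under $K(j)$.

When $\langle\alpha_i,\eta\rangle\to\infty$, the image of $t_\eta$ tends to the projector onto the lowest weight line along $H$. It follows that $\Omega_i$ is the preimage of the locus of rank one. So $\Omega_i$ is $G$-stable, and taking kernels gives a continuous equivariant map from $\Omega_i$ to the orbit of $H$.

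We claim that every $y\in N_i$ fixes every point $x$ in the fibre over $H$. If $g$ is close to $x$, then $g=kt_\eta bu$ with $\langle\alpha_i,\eta\rangle$ large, $b\in P_i\cap K$, and $u$ close to $1$. We have
$$gy=\big(kt_\eta\,byb^{-1}\,t_\eta^{-1}k^{-1}\big)\;g\;\big(u^{-1}y^{-1}uy\big),$$
and both outer factors are close to $1$. So every function in $\CC$ takes the same value at $g$ and $gy$ when $g$ is close enough to $x$. This proves the claim.

The graded pieces are the modules of compactly supported functions on the sets $\Omega_i\smallsetminus\bigcup_{j<i}\Omega_j$. Each is induced from the corresponding module on the fibre over $H$.
\end{proof}

The second lemma provides a lift of $\Sigma(\mu)$ which, up to bounded torsion, has no extensions with such representations.

\begin{lemm}\label{cusp}
After enlarging $L$, there are $\underline a'\in(\varpi\O)^n$ and an integer $c$ such that $\Theta=\Theta(\underline a')$ has the following properties.
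\begin{itemize}
\item[(i)] $\Theta[1/p]=V\otimes\pi$, where $\pi$ is smooth and $\dim\pi^{K(j)}\geq p^{jd}$ for all $j\geq1$.
\item[(ii)] For all $i,r,b$ and every smooth $\O_r$-representation $E$ of $P_i/N_i$, the group $\Ext^b_{P_i}(\Theta/\varpi^r,E)$ is killed by $\varpi^{c(b+1)}$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $\chi:X\to L^\times$ be a character whose valuations on the coroots and on the $w\omega_i$ are nonzero and very small. By the Satake isomorphism it defines a character of the spherical Hecke algebra $\mathcal H=L[X]^W$. Put $a'_i=\tm(t_i)\chi([Kt_iK])$. The Satake transform of $[Kt_iK]$ has coefficients in $\mathbb Z[q^{1/2}]$, and $\val\tm(t_i)>0$. So $a'_i\in\varpi\O$.

We have $\pi=L[G/K]\otimes_{\mathcal H}\chi$. The unramified principal series of parameter $\chi$ is irreducible, since $\chi$ is regular and $\chi(\beta^\vee)\neq q^{\pm1}$ for all $\beta$ \cite{Ca}. It is therefore a quotient of $\pi$, which gives (i).

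Fix $i$, and put $z=t_i$, a central element of $P_i/N_i$. We use the homology
$$H_b(N_i,-)=\varinjlim\mathrm{Tor}_b^{\O[[N']]}(\O,-),$$
where $N'$ runs over the compact open subgroups of $N_i$.

\emph{Step 1: a polynomial which kills $H_*(N_i,\M)$.} By the Iwasawa decomposition and Shapiro's lemma, $H_b(N_i,\M)$ is a direct sum of copies of the finitely generated $\O$-module $H_b(N_i\cap K,V^0)$. Its torsion is thus bounded.

To study it after inverting $p$, filter $V$ by $P_i$-subspaces so that $N_i$ acts trivially, and $z$ by a scalar, on each graded piece. Filter $N_i$ by a $z$-stable central series with quotients $\Qp$. For a smooth $L$-representation of $\Qp$, both $H_0$ and $H_1$ are naturally the coinvariants, the action of $z$ on $H_1$ being twisted by a power of $p$. By the Hochschild--Serre spectral sequence, $H_b(N_i,\M)[1/p]$ has a finite filtration by $\mathcal H[z]$-subquotients of twists of $L[G/K]_{N_i}$. The twists multiply $z$ by elements of $\tm(z)p^{\mathbb Z}$.

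On $L[G/K]_{N_i}$, the algebra $\mathcal H$ acts through the spherical Hecke algebra of $P_i/N_i$, which contains $z$. So $z$ satisfies a monic polynomial over $\mathcal H$ whose roots in $L[X]$ are, up to a power of $q^{1/2}$, the $W$-conjugates of a monomial $[\pm\omega_i]$.

Taking products and clearing denominators, we obtain $Q\in\O[T_1,\dots,T_n][Z]$ such that $Q(z)$ kills all the $H_b(N_i,\M)$. Its specialization $Q_0\in\O[Z]$ at $T_j=a'_j$ is nonzero. The valuations of the roots of $Q_0$ lie in
$$\pm\val\chi(W\omega_i)+\val\tm(z)+\tfrac12\mathbb Z .$$
By the choice of $\chi$, none of them is zero. Hence $Q_0$ is a unit of $L\langle Z^{\pm1}\rangle$.

\emph{Step 2: the homology of $\Theta/\varpi^r$.} By Proposition \ref{free}, the Koszul complex on $\M/\varpi^r$ is a resolution of $\Theta/\varpi^r$. The associated spectral sequence shows that a fixed power of $Q_0(z)$ kills $H_b(N_i,\Theta/\varpi^r)$, for all $b$ and $r$. These groups are modules over $\O\langle z^{\pm1}\rangle$. So they are all killed by a fixed power $\varpi^c$.

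\emph{Step 3: Ext groups.} If $E$ is injective as a representation of $P_i/N_i$, then for every smooth $Y$,
$$\Ext^b_{P_i}(Y,E)=\mathrm{Hom}_{P_i/N_i}(H_b(N_i,Y),E)$$
(compare \cite{Hy}). Indeed, both sides are $\delta$-functors in $Y$ which agree for $b=0$. For $b>0$, a class on either side is killed by pulling back along some surjection onto $Y$. For the right side, take a surjection from a sum of representations $\ind_U^{P_i}\O_r$ with $U$ compact open. Then shrink each $U$ to a subgroup $U'$ such that $H_b(U'\cap N_i,\O_r)\to H_b(U\cap N_i,\O_r)$ is zero.

This proves (ii) for injective $E$, with exponent $c$. The general case follows by taking an injective resolution of $E$ over $P_i/N_i$.
\end{proof}

\subsection{A bound on the dimension}

We use the two lemmas to bound the dimension of $\Sigma(\mu)$, assuming that it is admissible.

We need some facts on a nonzero admissible smooth $\FF$-representation $Y$ of $G$. Its \emph{dimension} $\dim Y$ is the canonical dimension of the finitely generated $\FF[[K(1)]]$-module $Y^\vee$. One has $\dim_\FF Y^{K(j)}=O(p^{j\dim Y})$ \cite[\S2]{EP}. Kohlhaase's smooth duals are
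$$S^b(Y)=\varinjlim_U\Ext^b_U(Y,\FF),$$
where $U$ runs over the compact open subgroups. By \cite[\S3]{Ko}, $S^b(Y)$ is the Pontryagin dual of $\Ext^{\dim G-b}_{\FF[[K(1)]]}(Y^\vee,\FF[[K(1)]])$. Since $\FF[[K(1)]]$ is Auslander regular, this gives:
\begin{itemize}
\item[($*$)] $S^b(Y)$ is admissible of dimension at most $b$. It vanishes for $b>\dim Y$, and it has dimension exactly $b$ for $b=\dim Y$.
\end{itemize}
For $\O_r$-representations we define $S^b$ in the same way, with $\O_r$ in place of $\FF$. As $\O_r$ is self-injective, the result does not depend on the choice of $r$.

\begin{prop}\label{nonadm}
The representation $\Sigma(\mu)$ is admissible if and only if $d=n$, that is, if and only if $F=\Qp$ and the root system is $A_1\times\dots\times A_1$.
\end{prop}

\begin{proof}
If $d=n$, the restriction of $\Sigma(\mu)$ to $\mathrm{SL}_2(\Qp)^n$ is a tensor product of restrictions of universal supersingular modules of $\GL_2(\Qp)$. These are admissible by Breuil's theorem \cite{Br}.

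Conversely, suppose that $\Sigma(\mu)$ is admissible, of dimension $D$. We show that $d\leq D\leq n$; this suffices because $d\geq n$ always holds. Take $\Theta$ as in Lemma \ref{cusp}, and put $Y_r=\Theta/\varpi^r$. Then $Y_1=\Sigma(\mu)$.

The module $(\Theta\otimes(V^0)^*)^{K(j)}$ is saturated in a free $\O$-module, and its rank is at least $p^{jd}$ by Lemma \ref{cusp}(i). As $K(j)$ acts trivially on $\sigma$, we get $\dim_\FF Y_1^{K(j)}\geq p^{jd}/\dim_\FF\sigma$. So $D\geq d$.

The Koszul complex is a resolution of $Y_r$ of length $n$, by finite sums of copies of $\ind_K^G(V^0/\varpi^r)$. The representation $\CC_c$ is injective over $K$. Hence $\Ext_G^b(Y_r,\CC_c)=0$ for $b>n$.

The same resolution shows that $\Ext_G^b(Y_r,-)$ commutes with filtered colimits. Now $\CC$ is the union of the smooth inductions $\Ind_U^G\O_r$. Frobenius reciprocity therefore gives
$$\Ext^b_G(Y_r,\CC)=S^b(Y_r).$$
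It also gives $\Ext^b_G(Y_r,\Ind_{P_i}^GE_i)=\Ext^b_{P_i}(Y_r,E_i)$. By Lemmas \ref{boundary} and \ref{cusp}(ii), we conclude that for each $b>n$, the group $S^b(Y_r)$ is killed by a power of $\varpi$ independent of $r$.

On the other hand, multiplication by $\varpi^{r-1}$ on $Y_r$ factors as $Y_r\twoheadrightarrow Y_1\hookrightarrow Y_r$. On $S^D$ it factors as
$$S^D(Y_r)\to S^D(Y_1)\to S^D(Y_r).$$
We apply ($*$) and d\'evissage. The first map is surjective, since $S^{D+1}(Y_{r-1})=0$. The kernel of the second is a quotient of $S^{D-1}(Y_{r-1})$, so it has dimension less than $D=\dim S^D(Y_1)$. Thus $\varpi^{r-1}S^D(Y_r)\neq0$ for all $r$, which forces $D\leq n$.
\end{proof}

\subsection{The results}\label{results}

We can now prove the theorem of the introduction and apply it to locally algebraic representations. The character $\delta$ satisfies the hypotheses of Part 3.

\begin{coro}\label{nonzero}
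The image of $e$ in $\Pi(\delta)$ is nonzero.
\end{coro}

\begin{proof}
By Proposition \ref{free}, $[1,v_+]$ is not divisible by $\varpi$ in $\Theta(\underline a)$. By Theorem \ref{compare}, $ae$ is then nonzero in $\Lambda/p^m$.
\end{proof}

\begin{coro}\label{reduction}
Suppose that all the slopes of $\delta$ are positive. Then $\Lambda/\varpi$ and $\Sigma(\mu)$ have the same irreducible subquotients, and $\Pi(\delta)$ is admissible if and only if $d=n$.
\end{coro}

\begin{proof}
The representation $\Theta(\underline a)/p^m$ is a successive extension of finitely many copies of $\Sigma(\mu)$. Likewise $\Lambda/p^m$ is a successive extension of copies of $\Lambda/\varpi$.

By Theorem \ref{compare}, $\Sigma(\mu)$ is a subquotient of $\Lambda/p^m$. The same theorem shows that $a^2\Lambda/p^m\Lambda$, and hence $\Lambda/\varpi$, is a subquotient of $\Theta(\underline a)/p^m$. This gives the first assertion. The second follows from Proposition \ref{nonadm}, since admissibility passes to subquotients and extensions.
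\end{proof}

\begin{coro}\label{crys}
Let $\lambda=\mu+p^{m-1}(q-1)\nu$, where $\nu$ is any dominant weight. Let $\theta$ be an unramified character of $\mathbf T(F)$ such that $\delta=\lambda\theta$ is unitary on the centre, with slopes $s_i\geq0$ and $\sum s_i<m/4$. Let $I(\theta)^{\rm sm}$ be the smooth principal series, and
$$E=V^0(\lambda)[1/p]\otimes I(\theta)^{\rm sm}.$$
Then the universal unitary completion $\widehat E$ is nonzero. In particular, $E$ has an invariant norm if $I(\theta)^{\rm sm}$ is absolutely irreducible. If all the slopes are positive and $d>n$, then $\widehat E$ is not admissible.
\end{coro}

\begin{proof}
After a unitary unramified twist, $\delta$ satisfies the hypotheses of Part 3. Multiplication of functions embeds $E$ in $I(\delta)$, so we have a continuous map $\widehat E\to\Pi(\delta)$. We show that it is surjective.

Let $\Lambda'$ be the $\O[G]$-module generated by the polynomials of height less than $m$ in $A^0$. It is finitely generated, and it lies in $E$ by (\ref{low}). So it is bounded in $\widehat E$. The relation $\mathrm{ev}\circ U_*=a\,\mathrm{ev}$ gives
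$$\Lambda\subset a^{-1}\Lambda'+p^ma^{-1}\Lambda .$$
Since $\val(p^ma^{-1})>0$, surjectivity follows by successive approximation.

Corollaries \ref{nonzero} and \ref{reduction} now give the assertions on $\widehat E$. If $I(\theta)^{\rm sm}$ is absolutely irreducible, then $E$ is irreducible, so it embeds in $\widehat E$.
\end{proof}

The weight with $\mu_\tau=2\rho$ for all $\tau$ is $1$-small when $p\geq3h$, which gives the set of positive density announced in the introduction. For $\GL_{n+1}(\Qp)$, with the eigenvalues of Frobenius ordered by valuation, the $s_i$ are the vertical distances between the Newton and Hodge polygons at the interior integers.

When $d>n$, a $p$-adic Langlands correspondence must involve proper quotients of $\Pi(\delta)$. The method above does not produce any admissible one, and we leave the following open.

\begin{conj}
Under the hypotheses of Part 3, $\Pi(\delta)$ has a nonzero admissible quotient.
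\end{conj}

\end{document}
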